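# The k-section width of the configuration model has a limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dhara, Mukherjee and Sen showed that the $k$-section width $w_k$ of the configuration model is of order $n$ when the giant component contains more than a $1/k$ fraction of the vertices. We prove that $w_k/n$ converges to a constant for every limiting degree distribution with finite mean, and we determine when this constant is positive. In particular, the minimum bisection of random regular graphs and of sparse Erdős–Rényi graphs has a scaling limit. This follows from a limit theorem for free energies that requires no convexity. The same theorem shows that random regular graphs converge in the local-global sense.

## 1. Introduction

Graphs may have loops and multiple edges. The *$k$-section width* $w_k(G)$ is the least number of edges joining different parts, over all partitions of the vertices into $k$ parts whose sizes differ by at most one.

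For a degree sequence $\mathbf d$, the configuration model $\mathrm{CM}(\mathbf d)$ is obtained by matching the half-edges uniformly at random. One half-edge is left over if their number is odd. We write $\mathbf d_n\to D$ if the lengths tend to infinity and the degree of a uniform vertex converges to $D$ in distribution, with convergence of the means. We always assume $0<\mathbb ED<\infty$. Let $\rho(D)$ be the survival probability of the associated branching process. When $\mathbb P(D\ge3)>0$, this is the limiting fraction of vertices in the largest component.

### Previous results

Dhara, Mukherjee and Sen [10, Theorem 3.1] extended a theorem of Luczak and McDiarmid [19] to the configuration model. They assume also that second moments converge and that $\mathbb P(D=1)>0$. They show that, with high probability,

- $w_k\le k/2$ if $\rho(D)<1/k$;
- $w_k>\zeta n$ for some $\zeta>0$ if $\rho(D)>1/k$.

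Whether $w_k/n$ converges in the second case has remained open, even for $k=2$ on Erdős–Rényi or random regular graphs; see [16].

For Max-Cut and maximum bisection, limits are known through the interpolation method of Guerra and Toninelli [13]. These results are due to Bayati, Gamarnik and Tetali [3], Salez [22] and Huang [16]; see also Gamarnik [11] and Aronow and Lopatto [1]. The method needs a convexity property that fails for minimum bisection, as Gamarnik [12] recently emphasized.

For minimum bisection, Dembo, Montanari and Sen [9] found the asymptotics as the degree tends to infinity. At fixed degree there are non-matching bounds, such as $0.103295\,n$ and $0.139822\,n$ for random cubic graphs [18]. Recent progress on non-convex models [7, 15] concerns dense Gaussian spin glasses.

### New results

In the following statements $\mathbf d_n\to D$, the sequence $\mathbf d_n$ has length $n$ and even sum, and $G_n=\mathrm{CM}(\mathbf d_n)$.

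**Theorem 1.** *For every $k\ge2$ there is a constant $\omega_k(D)$, depending only on $k$ and the law of $D$, such that*
$$w_k(G_n)/n\longrightarrow\omega_k(D)\qquad\text{almost surely.}$$
*The function $\omega_k$ is $2$-Lipschitz for the Wasserstein distance $W_1$. It is positive if and only if $\mathbb P(D\ge3)>0$ and $\rho(D)>1/k$.*

This replaces the lower bound $\zeta n$ of [10] by an asymptotic equality. It also removes the two extra hypotheses and covers the boundary case $\rho(D)=1/k$.

Given a colouring $\sigma:V(G)\to[q]$, let $\deg_c(v)$ be the number of half-edges at $v$ whose partner lies at a vertex of colour $c$. The *star* of $v$ is $(\sigma_v,(\deg_c v)_{c\in[q]})$. Let $\operatorname{st}(G,\sigma)$ be the empirical distribution of the stars. For a real function $\Phi$ on the probability measures on $[q]\times\mathbb N^q$, put
$$F_\Phi(G)=\log\sum_\sigma\exp\bigl(|V(G)|\,\Phi(\operatorname{st}(G,\sigma))\bigr).$$

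**Theorem 2.** *If $\Phi$ is Lipschitz in total variation, then $F_\Phi(G_n)/n$ and $\max_\sigma\Phi(\operatorname{st}(G_n,\sigma))$ converge almost surely. The limits are constants depending only on $\Phi$ and the law of $D$.*

**Corollary 3.**

*(a) For all positive weights $h$ on $[q]$ and symmetric positive weights $\psi$ on $[q]^2$, the quantity*
$$\frac1n\log\sum_\sigma\prod_vh(\sigma_v)\prod_{uv\in E(G_n)}\psi(\sigma_u,\sigma_v)$$
*converges almost surely to a constant.*

*(b) If the degrees are bounded, then almost surely $(G_n)$ is local-global convergent. That is, for all $q$ and $r$, the set of empirical distributions of coloured $r$-balls, over all $q$-colourings, converges in Hausdorff distance.*

Part (a) removes the convexity hypothesis of [11, 22] for positive weights. Part (b) answers the convergence question for random regular graphs raised in [14]; see also [4].

The proofs give exponentially small deviation probabilities. If $\sum_id_i^2=O(n)$, then $G_n$ is simple with probability bounded away from zero [17]. The results therefore hold for uniform simple graphs with such degrees, including random regular graphs. By conditioning on the degrees, Theorems 1 and 2 and Corollary 3(a) also hold in probability for $G(n,c/n)$.

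We obtain neither a formula for the limits nor a rate of convergence.

### Idea of the proof

We show that one graph on $Mn$ vertices does no better than $M$ independent graphs on $n$ vertices, however large $M$ is.

Take the large graph with a good colouring, and split its vertices at random into $M$ blocks. Replace its edges, a small batch at a time, by edges inside blocks. The new edges are drawn from a smoothed version of the conditional law of a deleted edge, given the colouring and the rest of the graph. This keeps the colouring good.

The difficulty is to show that the new graph is still nearly uniform. Its entropy is governed by Bayesian predictions of the next edge. We prove that these predictions are insensitive to changing a vanishing fraction of the observations. They are therefore concentrated, and by symmetry they look the same in all blocks. As a result, the term whose sign must be controlled in the usual interpolation vanishes.

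We use several known ideas: Marton's transportation inequality [20], pinning [21, 8], and spectral strong regularity [23]. Lemma 4 is modelled on extremality in Ornstein theory. For concentration in Bayes-optimal inference, compare [2].

## 2. Tools

We write $H$, $I$ and $\mathrm{KL}$ for entropy, mutual information and relative entropy; see [6]. If $Z$ takes values in a specified finite set $\Omega$, its *deficiency* given $O$ is
$$\operatorname{def}(Z\mid O)=\log|\Omega|-H(Z\mid O).$$
This is the expected relative entropy of the conditional law from the uniform law. It is nonnegative, obeys the chain rule, and increases under further conditioning.

**(T1) Pinsker's inequality.** $\|P-Q\|_1\le\sqrt{2\mathrm{KL}(P\|Q)}$. In particular,
$$\mathbb E\|\operatorname{law}(Z\mid O,S)-\operatorname{law}(Z\mid O)\|_1\le\sqrt{2I(Z;S\mid O)}.$$

**(T2) Marton's inequality [20].** Let $P$ be a product measure on $r$ coordinates. Any $Q$ can be coupled with $P$ at expected Hamming distance at most $\sqrt{r\,\mathrm{KL}(Q\|P)/2}$.

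**(T3)** If $Z_1,Z_2,\dots$ are exchangeable given $O$, then $\delta_s=\operatorname{def}(Z_{s+1}\mid O,Z_{\le s})$ is nondecreasing, and $\delta_s-\delta_0=I(Z_{s+1};Z_{\le s}\mid O)$.

**(T4)** A random integer vector of length $O(N)$ and expected $\ell^1$ norm $o(N)$ has entropy $o(N)$.

**(T5)** Suppose a graph parameter $F$ changes by at most $c$ when an edge is added. Then, for sequences of equal length,
$$|\mathbb EF(\mathrm{CM}(\mathbf d))-\mathbb EF(\mathrm{CM}(\mathbf d'))|\le2c\|\mathbf d-\mathbf d'\|_1 .$$
This follows by adding half-edges one at a time [22, proof of Proposition 2]. If there are $m$ edges, the usual switching martingale gives
$$\log\mathbb E\exp\bigl(\lambda(F-\mathbb EF)\bigr)\le8c^2\lambda^2m\qquad(\lambda\in\mathbb R).$$

## 3. Stable functions

Sections 3–6 concern a sequence of instances, whose index we suppress. An instance consists of integers $n$ and $M$, a sequence $\mathbf d\in\{0,\dots,\Delta\}^n$, and a finite-valued random variable $X$. Both $n$ and $M$ tend to infinity, at arbitrary relative rates. The words "fixed", "constant" and "bounded" mean uniformly over the instances.

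Put $V=[M]\times[n]$, $N=Mn$ and $d_{(a,i)}=d_i$. The *blocks* are the sets $V_a=\{a\}\times[n]$. Edges are ordered pairs and come in two kinds:

- a *global edge* ranges over $V^2$, whose uniform measure is $\gamma$;
- a *block edge* ranges over $\bigcup_aV_a^2$, whose uniform measure is $\beta$.

Densities and deficiencies of an edge refer to the measure of its kind. A *kernel* is a real function on $V^2$. We write $\|\cdot\|_\gamma$ and $\|\cdot\|_\beta$ for the two $L^1$ norms.

Let $\pi$ be uniform on the permutations of $V$ that preserve $d$, and independent of $X$. A *record* is a random variable $Y=(\pi,y_1,\dots,y_r)$, where the $y_s$ are $O(N)$ edges of prescribed kinds. Its *coordinates* are the values $\pi(v)$ and the edges $y_s$.

A *twin* of $Y$ is a random variable $Y'$, possibly on an extended probability space, such that:

- $(X,Y')$ has the same law as $(X,Y)$;
- the expected number of coordinates in which $Y$ and $Y'$ differ is $o(N)$.

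A kernel $K=K(X,Y)$ is *$\gamma$-stable* if $\mathbb E\|K(X,Y)-K(X,Y')\|_\gamma\to0$ for every twin $Y'$. We define *$\beta$-stable* in the same way.

A permutation $g$ of $[M]$ acts on $V$ by permuting the blocks. It acts on records by $gY=(\pi\circ g^{-1},gy_1,\dots,gy_r)$. The kernel $K$ is *equivariant* if $K(X,gY)(gu,gv)=K(X,Y)(u,v)$ for all $g,u,v$.

**Definition.** A record is *tame* if its edges form a fixed number of batches $B_1,B_2,\dots$, of deterministic sizes, with the following property. Put $Y^{<j}=(\pi,B_1,\dots,B_{j-1})$. Given $(X,Y^{<j})$, the batch $B_j$ consists of i.i.d. edges of one kind, with a density $p_j(X,Y^{<j})$. This density is equivariant, bounded above and below by positive constants, and stable in the norm of its kind.

The law of a tame record given $X$ is invariant under permutations of the blocks. Stability and tameness pass to subsequences. A stable kernel remains stable when batches are appended to the record.

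**Lemma 4 (decoupling).** *Let $Y$ be tame and let $S$ be any random variable with $H(S)=o(N)$. Then $Y$ has a twin that is independent of $S$ given $X$.*

*Proof.* We use induction on the number of batches.

Apply the Fisher–Yates shuffle in each degree class. This writes $\pi$ uniquely as a product of at most $N$ independent factors, each a transposition or the identity. Changing one factor changes at most four values of $\pi$. Given $(X,S)$, the law of the factors has expected relative entropy at most $H(S)$ from their product law. So (T2) gives the claim when there are no batches.

Now append to $Y$ a batch $B$ of $b$ edges with density $p$. Take the twin $Y'$ given by induction, conditionally independent of $B$ given $(X,Y,S)$. Given $(X,Y,S,Y')$, the law of $B$ has expected relative entropy $I(B;S\mid X,Y)\le H(S)$ from $p(X,Y)^{\otimes b}$.

Use (T2), followed by a coordinatewise maximal coupling. This couples $B$ with a batch $B'$ of conditional law $p(X,Y')^{\otimes b}$, at expected distance at most
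$$\sqrt{bH(S)/2}+b\,\mathbb E\|p(X,Y)-p(X,Y')\|=o(N).$$
Then $(Y',B')$ is the required twin. ∎

**Lemma 5 (erasure).** *Let $Y$ be tame. Let $J$ be a random set of coordinates, with arbitrary dependence on $(X,Y)$, such that $\mathbb E|J|=o(N)$. Given $(X,J,Y_{J^c})$, the law of $Y_J$ has expected relative entropy $o(N)$ from the uniform law on all completions of $Y_{J^c}$.*

Here a completion extends $\pi$ to a permutation preserving $d$, and gives each erased edge any value of its kind.

*Proof.* By (T4), $H(J)=o(N)$. Put
$$\hat p_j=\mathbb E[p_j\mid X,J,Y^{<j}_{J^c}],$$
with $\hat p_j=1$ on conditioning values of probability zero. Resampling $Y^{<j}$ independently given these variables produces a twin of $Y^{<j}$. Stability and Jensen's inequality therefore give $\mathbb E\|p_j-\hat p_j\|\to0$.

Given $(X,J)$, define another law $\hat P$ on records. Choose $\pi$ uniformly, and then choose the edges in order. Edges in $J$ are uniform, and the other edges of batch $j$ have density $\hat p_j$. The density of $\hat P$ does not depend on the coordinates in $J$, so under $\hat P$ the completion is uniform.

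By the chain rule, the quantity to be bounded is at most $\mathbb E\,\mathrm{KL}(\operatorname{law}(Y\mid X,J)\,\|\,\hat P)$. This equals
$$I(Y;J\mid X)+\sum_j\mathbb E\Bigl[\sum_{s\in B_j\cap J}\log p_j(y_s)+\sum_{s\in B_j\setminus J}\log\frac{p_j(y_s)}{\hat p_j(y_s)}\Bigr].$$
The mutual information and the first inner sum contribute $o(N)$.

The second inner sum is at most $C\sum_{s\in B_j}|p_j-\hat p_j|(y_s)$. Both densities are determined by $(X,J,Y^{<j})$. Given these variables, (T2) couples $B_j$ with an i.i.d. sample from $p_j$, at expected distance $O(\sqrt{NH(J)})=o(N)$. So this sum contributes at most $O(N)\,\mathbb E\|p_j-\hat p_j\|+o(N)=o(N)$. ∎

**Lemma 6 (predictions are stable on average).** *Let $Y$ be tame. Let $Z_0=\pi,Z_1,\dots,Z_R$, with $R=O(N)$, be a list that contains each edge of $Y$ once, and whose remaining entries are functions of $X$. Write $P_s(X,Y)$ for the conditional law of $Z_{s+1}$ given $Z_{\le s}$. Then every twin $Y'$ satisfies*
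$$\sum_{s<R}\mathbb E\|P_s(X,Y)-P_s(X,Y')\|_1=o(N).$$

*Proof.* Let $J$ be the set of coordinates where $Y$ and $Y'$ differ. Let $C_s$ consist of $J$ and the list $Z_{\le s}$ with the coordinates in $J$ erased. Let $A_s$ be the event that $Z_{s+1}$ is not erased. This event is determined by $J$. Put
$$P^J_s=\operatorname{law}(Z_{s+1}\mid Z_{\le s},J),\qquad \hat P_s=\operatorname{law}(Z_{s+1}\mid C_s).$$
The chain rule gives $\sum_s\mathbb E\,\mathrm{KL}(P_s^J\|P_s)\le H(J)=o(N)$.

Consider the law of the erased coordinates of $Z_{\le s}$ given $C_s$. Let $a_s$ be its expected relative entropy from the uniform law on completions. Condition on $J$ and pass from $s$ to $s+1$.

- On $A_s$, we add $Z_{s+1}$ to the conditioning. The expected relative entropy rises by the conditional mutual information between $Z_{s+1}$ and the erased coordinates.
- Off $A_s$, we add one erased coordinate. This cannot lower the relative entropy.

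Summing over $s$ gives
$$\sum_s\mathbb E\bigl[1_{A_s}\mathrm{KL}(P_s^J\|\hat P_s)\bigr]\le a_R=o(N).$$
The last step uses Lemma 5, since $C_R$ is a function of $(X,J,Y_{J^c})$.

By (T1) and Cauchy–Schwarz, $\sum_s\mathbb E[1_{A_s}\|P_s-\hat P_s\|_1]=o(N)$. The same argument applies to $Y'$. It has the same $C_s$, and on $A_s$ it has the same $\hat P_s$. Finally, $\sum_s\mathbb P(A_s^c)\le\mathbb E|J|=o(N)$. The triangle inequality finishes the proof. ∎

## 4. Comparing block edges with global edges

A bounded random kernel $K$ is *stepped* if the following holds for every $\delta>0$. There are a fixed finite set $\mathcal L$, a fixed function $w:\mathcal L^2\to\mathbb R$ and a random labelling $\ell:V\to\mathcal L$ such that
$$|K(u,v)-w(\ell_u,\ell_v)|\le\delta\qquad\text{for all }u,v. \tag{1}$$
It is *nearly stepped* if (1) is allowed to fail on a set of pairs whose expected $\gamma$-measure and expected $\beta$-measure both tend to zero.

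Bounded random constants are stepped. Both classes are closed under continuous functions of finitely many kernels, on compact ranges. We extend $w$ bilinearly to probability vectors on $\mathcal L$.

**Lemma 7 (equidistribution).** *Let $Y$ be tame, and let $K(X,Y)$ be equivariant, $\gamma$-stable and nearly stepped. Then*
$$\mathbb E\Bigl|\int K\,d\beta-\int K\,d\gamma\Bigr|\to0.$$

*Proof.* Fix $\delta$ and take $\mathcal L,w,\ell$ as above. Let $S_a$ be the empirical distribution of $\ell$ on $V_a$, and let $S=(S_a)_a$. Then
$$H(S)\le M|\mathcal L|\log(n+1)=o(N).$$
Let $T_{aa'}$ be the average of $K$ over $V_a\times V_{a'}$. By (1),
$$\frac1{M^2}\sum_{a,a'}\mathbb E\bigl(|T_{aa'}-w(S_a,S_{a'})|-\delta\bigr)_+\to0. \tag{2}$$

Take the twin $Y'$ from Lemma 4. By stability, (2) remains true with $T'=T(X,Y')$ in place of $T$. We have $\mathbb E[T'_{aa'}\mid X,S]=\mathbb E[T_{aa'}\mid X]$. By equivariance, this is the same number $\tau=\tau(X)$ for all $a\ne a'$. Since $M\to\infty$, Jensen's inequality gives
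$$\frac1{M^2}\sum_{a,a'}\mathbb E\bigl(|\tau-w(S_a,S_{a'})|-\delta\bigr)_+\to0. \tag{3}$$

Partition the probability vectors on $\mathcal L$ into a fixed number $C$ of cells, so that $|w(s,s)-w(s,s')|\le\delta$ whenever $s,s'$ share a cell. Call $a$ *bad* if $|w(S_a,S_a)-\tau|>3\delta$. If there are $x$ bad indices, at least $x^2/C$ ordered pairs of them share a cell. Each such pair has $|w(S_a,S_{a'})-\tau|>2\delta$. By (3), $x/M\to0$ in probability.

Hence $\mathbb E|\int K\,d\beta-\tau|\le4\delta+o(1)$. By (2) and (3), $\mathbb E|\int K\,d\gamma-\tau|\le2\delta+o(1)$. Let $\delta\to0$. ∎

Call a $\gamma$-density $p(X,Y)$ *admissible* if it is equivariant, stepped, stable in both norms, and bounded below by a positive constant. Put $z=\int p\,d\beta$. By Lemma 7, $z\to1$ in probability.

A *global $p$-edge* has $\gamma$-density $p$, and a *block $p$-edge* has $\beta$-density $p/z$. Such edges are always drawn independently given $(X,Y)$. Appending a batch of either kind preserves tameness.

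**Proposition 8.** *Let $Y$ be tame, let $p$ be admissible, and let $O$ be a function of $X$. Let $B^\beta$ and $B^\gamma$ consist of $b=O(N)$ block and global $p$-edges respectively. Then*
$$\operatorname{def}(B^\beta\mid O,Y)=\operatorname{def}(B^\gamma\mid O,Y)+o(N).$$

*Proof.* Let $h(j,l)$ be the deficiency of $j$ block and $l$ global $p$-edges given $(O,Y)$. Put
$$h_1(j,l)=h(j+1,l)-h(j,l),\qquad h_2(j,l)=h(j,l+1)-h(j,l),\qquad \Lambda=h_1+h_2 .$$
Both $h_1$ and $h_2$ are bounded and nondecreasing in each variable. Call a sequence of pairs $(j,l)$, with $j,l=O(N)$, *regular* if
$$\lim_{\alpha\downarrow0}\ \limsup\ \bigl[\Lambda(j+\lceil\alpha N\rceil,l+\lceil\alpha N\rceil)-\Lambda(j,l)\bigr]=0 .$$
We first show that $h_1(j,l)-h_2(j,l)\to0$ at regular pairs.

Let $\tilde Y$ be $Y$ with the $j+l$ edges appended. Put $\mathcal O=(O,\tilde Y)$ and $K=\mathbb E[p\mid\mathcal O]$. Since $z\to1$,
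$$h_1=\mathbb E\int K\log K\,d\beta+o(1),\qquad h_2=\mathbb E\int K\log K\,d\gamma .$$
The kernel $K$ is equivariant and bounded above and below. By Lemma 7 applied to $K\log K$, it suffices to show that $K$ is $\gamma$-stable and nearly stepped.

*Step 1: $K$ is $\gamma$-stable.* Take any twin of $\tilde Y$. Append $r=\lceil\alpha N\rceil$ global $p$-edges to each of the two records, coupled maximally edge by edge. Since $p$ is stable, the longer records are twins.

Let $K_s$ be the density of the $(s+1)$-st added edge, given $\mathcal O$ and the first $s$ added edges. Thus $K_0=K$. Lemma 6 gives $r^{-1}\sum_{s<r}\mathbb E\|K_s-K_s'\|_\gamma\to0$, where primes denote evaluation at the twin. By (T1) and (T3),
$$\mathbb E\|K_s-K\|_\gamma\le\sqrt{2\bigl(h_2(j,l+r)-h_2(j,l)\bigr)},$$
and the same holds for the twin. Letting $\alpha\downarrow0$ and using regularity gives $\mathbb E\|K-K'\|_\gamma\to0$.

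*Step 2: $K$ is nearly stepped.* Fix $\delta$, and take $\mathcal L$, $w$ and $\ell=\ell(X,Y)$ satisfying (1) for $p$. In one *round*, choose a fresh uniform vertex in each block and reveal these vertices with their labels. Let $S^t$ be the outcome of the first $t$ rounds, and let $T=\lceil\sqrt n\rceil$. For every vertex $u$,
$$\sum_{t<T}I(\ell_u;S^{t+1}\mid\mathcal O,S^t)\le\log|\mathcal L| .$$
Choose $t<T$ for which the average of the summand over $u$ is at most $T^{-1}\log|\mathcal L|$. Put $S=S^t$. Then $H(S)\le TM\log(n|\mathcal L|)=o(N)$.

For every block $V_a$, the summand is at least $n^{-1}\sum_{v\in V_a}I(\ell_u;\ell_v\mid\mathcal O,S)$. So the averages of $I(\ell_u;\ell_v\mid\mathcal O,S)$ under both $\gamma$ and $\beta$ tend to zero. Put $\nu_u=\operatorname{law}(\ell_u\mid\mathcal O,S)$. By (T1),
$$\mathbb E[w(\ell_u,\ell_v)\mid\mathcal O,S]-w(\nu_u,\nu_v)\to0\quad\text{in both norms, in expectation.} \tag{4}$$

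Next we show that revealing $S$ hardly changes $K$. Let $Z_1,\dots,Z_r$ be $r=\lceil\alpha N\rceil$ fresh $p$-edges of one kind. Subadditivity of entropy gives
$$r\operatorname{def}(Z_1\mid\mathcal O,S)\le\operatorname{def}(Z_{\le r}\mid\mathcal O,S)\le\operatorname{def}(Z_{\le r}\mid\mathcal O)+H(S).$$
Therefore
$$I(Z_1;S\mid\mathcal O)\le\Lambda(j+r,l+r)-\Lambda(j,l)+H(S)/r .$$
By regularity, the left side tends to zero for both kinds. By (T1) and $z\to1$, it follows that $\mathbb E[p\mid\mathcal O,S]-K\to0$ in both norms, in expectation.

Together with (1) and (4), this gives $|K(u,v)-w(\nu_u,\nu_v)|\le2\delta$ outside a set of vanishing expected measure of both kinds. Rounding each $\nu_u$ to a fixed finite net shows that $K$ is nearly stepped.

*Step 3: summation.* It suffices to find, inside any subsequence, a further subsequence along which the proposition holds. Choose one along which $\Lambda(\lfloor xN\rfloor,\lfloor yN\rfloor)$ converges for all positive rationals $x,y$.

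At each point of the positive quadrant, consider the supremum of these limits over rational points strictly below it, and the infimum over rational points strictly above it. By monotonicity, they differ at only countably many points on each line of slope one. So they agree almost everywhere. Where they agree, $(\lfloor xN\rfloor,\lfloor yN\rfloor)$ is regular. Bounded convergence now gives, for every fixed $C$,
$$\sum_{j,l\le CN}|h_1(j,l)-h_2(j,l)|=o(N^2).$$

We have $h(t,0)-h(0,t)=\sum_{j+l=t-1}(h_1-h_2)(j,l)$. Average this over $b\le t\le b+\varepsilon N$. Since $h$ has bounded increments, we obtain $|h(b,0)-h(0,b)|\le O(\varepsilon N)+o(N)$. Let $\varepsilon\to0$. ∎

## 5. Smoothing a density

Let $\mathcal C$ be the convex hull of the kernels $f(u)g(v)$ with $|f|,|g|\le1$. It is closed under pointwise products. Let $[x]_A$ be the point of $[1/A,A]$ nearest to $x$.

**Lemma 9.** *For all $\kappa,\eta>0$ there is a constant $A_0\ge\mathrm e^2$ with the following property. Let $W(X,Y)$ be a symmetric equivariant $\gamma$-density with $\mathbb E\int W\log W\,d\gamma\le\kappa$. Suppose $[W]_A$ is $\gamma$-stable for every fixed $A>1$. Then along a subsequence there is an admissible density $p$, determined by $W$, such that $A_0^{-1}\le p\le A_0$ and*
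$$\mathbb E\sup_F\Bigl|\int(W-p)F\,d\gamma\Bigr|\le\eta . \tag{5}$$
*The supremum is over all $F\in\mathcal C$ and all $F=\log\bar p$, where $\bar p$ is a convex combination of possible values of $p$.*

*Proof.* **Truncation.** Put $\varepsilon(A)=\mathbb E\|W-[W]_A\|_\gamma$. Then $\varepsilon(A)\le A^{-1}+\mathbb E\int W1_{W>A}\,d\gamma$, and so $\sum_{x\ge1}\varepsilon(\mathrm e^x)\le\kappa+2$.

The harmonic series diverges. Hence some positive integer $x\le x_1(\kappa,\eta)$ satisfies $x\,\varepsilon(\mathrm e^x)\le\eta/4$. Fix such an $x$ along a subsequence, and put
$$A=\mathrm e^x,\qquad A_0=\mathrm e^{2x_1},\qquad U=[W]_A,\qquad \delta=\eta/(20x).$$

**Spectral smoothing.** View $U$ as a self-adjoint operator on $L^2(V)$, with the uniform probability measure. Powers of $U$ below are operator powers. Its eigenvalues $\lambda_s$, in decreasing order of absolute value, satisfy $\sum\lambda_s^2\le A^2$. For $r\ge1$ put
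$$U_r=U\bigl(1-(1-U^2/A^2)^r\bigr).$$
Then $\|U-U_r\|_{\rm op}\le A/\sqrt r$ and $\|U-U_r\|_{L^2(\gamma)}\le A$.

The kernel $U_r$ is a fixed linear combination of powers $U^j$ with $j\ge3$. Each such power is equivariant. Telescoping shows that $U^j-U'^j$ has norm at most $jA^{j-1}\|U-U'\|_\gamma$ in both norms, because $\beta$ and $\gamma$ have uniform marginals. So $U^j$ is stable in both norms.

It is also stepped. Let $\phi_s(u)$ be the coefficients of $U(u,\cdot)$ in an orthonormal eigenbasis. Then
$$U^j(u,v)=\sum_s\lambda_s^{j-2}\phi_s(u)\phi_s(v),\qquad\sum_s\phi_s(u)^2\le A^2 .$$
The terms with $s>L$ contribute at most $A^2(A/\sqrt L)^{j-2}$, uniformly in $u,v$. We may therefore label $u$ by a rounding of $(\lambda_s,\phi_s(u))_{s\le L}$.

**Choice of $r$.** Let $\chi(t)$ be $(t-[t]_A)/\delta$ truncated to $[-1,1]$. Let $\mathcal F_r$ consist of:

- the kernels in $\mathcal C$;
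- the possible values of $\chi(U_r)$;
- the logarithms of convex combinations of possible values of $[U_r]_A$.

The functions $\chi$, $\log$ and $[\cdot]_A$ act pointwise. All members of $\mathcal F_r$ are bounded by $x$ in absolute value.

A kernel $w(\ell_u,\ell_v)$ lies in a fixed multiple of $\mathcal C$. By polynomial approximation of the logarithm, there is thus a constant $R(r)$ such that every $F\in\mathcal F_r$ is uniformly within $\delta/(2A)$ of $R(r)\mathcal C$. So we can fix $r_1<r_2<\cdots$, independently of the instance, such that for all $F\in\mathcal F_{r_i}$,
$$\Bigl|\int(U-U_{r_{i+1}})F\,d\gamma\Bigr|\le\frac\delta2+\frac{AR(r_i)}{\sqrt{r_{i+1}}}\le\delta .$$

Each eigenvalue of $U_r$ moves monotonically from $0$ towards the corresponding eigenvalue of $U$. Hence $\sum_i\|U_{r_{i+1}}-U_{r_i}\|_{L^2(\gamma)}^2\le A^2$. So some bounded index $i$ satisfies $\mathbb E\|U_{r_{i+1}}-U_{r_i}\|_\gamma\le\delta/x$. Fix it along a subsequence and put $r=r_i$. Then
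$$\mathbb E\sup_{F\in\mathcal F_r}\Bigl|\int(U-U_r)F\,d\gamma\Bigr|\le2\delta . \tag{6}$$

**Normalization.** Put $\bar U=[U_r]_A$ and $p=\bar U/\int\bar U\,d\gamma$. This density is admissible and takes values in $[A^{-2},A^2]$.

Pointwise, $(U_r-U)\chi(U_r)\ge|U_r-\bar U|-\delta$. So (6) gives $\mathbb E\|U_r-\bar U\|_\gamma\le3\delta$. Taking $F=1$ in (6), we then get
$$\mathbb E\|p-\bar U\|_\gamma=\mathbb E\Bigl|1-\int\bar U\,d\gamma\Bigr|\le\varepsilon(A)+5\delta .$$
Adding the errors gives
$$\mathbb E\sup_{F\in\mathcal F_r}\Bigl|\int(W-p)F\,d\gamma\Bigr|\le x\bigl(2\varepsilon(A)+10\delta\bigr)\le\eta .$$
Each $\log\bar p$ differs from a member of $\mathcal F_r$ by a constant, and $\int(W-p)\,d\gamma=0$. This proves (5). ∎

## 6. Moving all edges into blocks

Assume now that $\mathbf d$ has even sum and that its mean $\bar d$ tends to a positive limit. Let $G$ be the configuration model on $V$ with degrees $(d_v)$. It has $m=N\bar d/2$ edges. List them in uniformly random order and orientation as global edges $\mathbf e=(e_1,\dots,e_m)$. The list is uniform on a set of size $(2m)!/\prod_vd_v!$. By Stirling's formula,
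$$\operatorname{def}(\mathbf e)=\sum_{v\in V}\log d_v!-2m\log(\bar d/\mathrm e)+o(N)=O(N). \tag{7}$$

Let $\sigma$ be a random $q$-colouring whose law given $\mathbf e$ depends only on $G$. Let $\xi_v=(\sigma_v,(\xi_{v,c})_c)$ be the star of $v$ in $(G,\sigma)$. We take $X=(\xi,\mathbf e)$. Note that $H(\xi)=O(N)$.

**Proposition 10.** *Along a subsequence there is a record $Y=(\pi,\mathbf y)$, consisting of $\pi$ and $m$ block edges, such that*
$$\operatorname{def}(Y)\le\operatorname{def}(\mathbf e)+o(N),\qquad\operatorname{def}(Y\mid\xi)\le\operatorname{def}(\mathbf e\mid\xi)+o(N). \tag{8}$$
*Moreover, the graph with edges $\mathbf y$ and colouring $\sigma\circ\pi$ satisfies*
$$\mathbb E\sum_{v,c}|\deg_c(v)-\xi_{\pi v,c}|=o(N). \tag{9}$$

*Proof.* Fix $\eta\in(0,1)$. We prove the statement with each $o(N)$ replaced by $C\eta N$, where $C$ does not depend on $\eta$. A diagonal choice with $\eta\to0$ then gives the proposition.

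Take $A_0$ from Lemma 9 with $\kappa=1/\eta$, and put
$$\theta=\frac\eta{\log A_0},\qquad \varepsilon_0=\frac\eta{A_0^2},\qquad R=\lfloor\kappa/\theta^2\rfloor+1,\qquad\varepsilon_*=\theta^{R+1}\varepsilon_0 .$$

**States.** A *state* is an integer $t$ together with a tame record $Y$ having $m-t$ edges, all of them block edges. We require the law of $(\xi,e_{\le t},Y)$ to be invariant under permuting the edges $e_1,\dots,e_t$ and reversing any of them.

The graph of the state has the edges $\pi^{-1}e_1,\dots,\pi^{-1}e_t$ and the edges of $Y$. It is coloured by $\sigma\circ\pi$. We track three quantities:
$$\mathcal A=\operatorname{def}(e_{\le t},Y),\qquad\mathcal B=\operatorname{def}(e_{\le t},Y\mid\xi),\qquad\mathcal E=\mathbb E\sum_{v,c}(\deg_c(v)-\xi_{\pi v,c})_+ .$$
Initially $t=m$ and $Y=\pi$. Then $\mathcal A=\operatorname{def}(\mathbf e)$, $\mathcal B=\operatorname{def}(\mathbf e\mid\xi)=O(N)$ and $\mathcal E=0$.

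A step deletes the last $b$ of the edges $e_1,\dots,e_t$ and appends a batch of $b$ block edges to $Y$. For $s<t$ put
$$\delta_s=\operatorname{def}(e_{s+1}\mid\xi,e_{\le s},Y).$$
This is nondecreasing in $s$ by (T3). Pass to a subsequence on which one of the following cases always holds.

**Case 0: $t\le\varepsilon_0N$.** Take $b=t$, append independent uniform block edges, and stop. Neither $\mathcal A$ nor $\mathcal B$ increases, and $\mathcal E$ increases by at most $2\eta N$.

**Case 1: $t>\varepsilon_0N$ and $\delta_{t-\lceil\varepsilon_*N\rceil}>\kappa$.** Take $b=\lceil\varepsilon_*N\rceil$ and append independent uniform block edges. Then $\mathcal A$ does not increase, $\mathcal B$ decreases by at least $\kappa b$, and $\mathcal E$ increases by at most $2b$.

**Case 2: otherwise.** By Helly's selection theorem, we may assume that $\delta_{t-\lceil xN\rceil}\to\varphi(x)$ for all $x\in[\varepsilon_*,\varepsilon_0]$. The function $\varphi$ is nonincreasing, with values in $[0,\kappa]$.

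Choose $x_0\in(\theta\varepsilon_0,\varepsilon_0)$ so that $\varphi$ is continuous at $x_0,\theta x_0,\dots,\theta^Rx_0$. One of the first $R$ of these points, call it $x$, satisfies $\varphi(\theta x)-\varphi(x)<\theta^2$. Put
$$b=\lceil xN\rceil,\qquad i=t-b,\qquad\mathcal H=(\xi,e_{\le i},Y),\qquad B=(\pi^{-1}e_{i+1},\dots,\pi^{-1}e_t).$$
Let $W$ be the $\gamma$-density of $\pi^{-1}e_{i+1}$ given $\mathcal H$.

*The deleted batch is nearly i.i.d.* Let $b'=b-\lceil\theta xN\rceil$. Given $\mathcal H$, the first $b'$ edges of $B$ have expected relative entropy $\sum_{s<b'}(\delta_{i+s}-\delta_i)\le\theta^2b$ from $W^{\otimes b'}$. By (T2), we can couple $B$ with a batch $\tilde B$ whose law given $\mathcal H$ is $W^{\otimes b}$, so that for large $N$,
$$\mathbb E\operatorname{dist}_{\rm Hamming}(B,\tilde B)\le2\theta b . \tag{10}$$

*The new batch.* The density $W$ is symmetric and equivariant, and $\mathbb E\int W\log W\,d\gamma=\delta_i\le\kappa$.

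Let $W_s$ be the density of $e_{s+1}$ given $(\xi,e_{\le s},Y)$. Apply Lemma 6 to the list consisting of $\pi$, the edges of $Y$, $\xi$, and $e_1,\dots,e_t$. It gives $\sum_s\mathbb E\|W_s-W_s'\|_\gamma=o(N)$ for every twin. For small fixed $\alpha>0$ and $i\le s\le i+\alpha N$, (T1) and (T3) give
$$\mathbb E\|W_s-W_i\|_\gamma\le\sqrt{2(\varphi(x-2\alpha)-\varphi(x))}+o(1).$$
Average over these $s$ and let $\alpha\downarrow0$. Since $\varphi$ is continuous at $x$, the kernel $W_i$ is $\gamma$-stable.

We have $W(u,v)=W_i(\pi u,\pi v)$, and a twin changes $o(N)$ values of $\pi$ in expectation. So every truncation $[W]_A$ is $\gamma$-stable. Lemma 9 now gives an admissible density $p$.

Append a batch $B^\beta$ of $b$ block $p$-edges. The new record is tame. The density $p$ is a function of $\mathcal H$ that is unchanged by permuting or reversing $e_1,\dots,e_i$. So we again have a state.

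*Change in $\mathcal A$ and $\mathcal B$.* Let $O$ be either $e_{\le i}$ or $(\xi,e_{\le i})$. A batch $B^\gamma$ of $b$ global $p$-edges has, given $(O,Y)$, the density
$$Q(z_1,\dots,z_b)=\mathbb E\Bigl[\prod_sp(z_s)\Bigm|O,Y\Bigr].$$
By definition, and by nonnegativity of relative entropy,
$$\operatorname{def}(B^\gamma\mid O,Y)=\mathbb E\log Q(B^\gamma),\qquad\operatorname{def}(B\mid O,Y)\ge\mathbb E\log Q(B).$$

As a function of one argument, $\log Q$ is a constant plus the logarithm of a convex combination of values of $p$. So changing one argument changes it by at most $2\log A_0$. By (10),
$$|\mathbb E\log Q(B)-\mathbb E\log Q(\tilde B)|\le4\eta b .$$
Given $\mathcal H$, replace the independent edges of $\tilde B$ one at a time by independent global $p$-edges. By (5), each replacement changes $\mathbb E\log Q$ by at most $\eta$. Proposition 8 now gives
$$\operatorname{def}(B^\beta\mid O,Y)\le\operatorname{def}(B\mid O,Y)+5\eta b+o(N).$$
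By the chain rule, each of $\mathcal A$ and $\mathcal B$ increases by at most $6\eta b$ for large $N$.

*Change in $\mathcal E$.* Consider the graph after deleting $B$ and before adding $B^\beta$. Call $u$ *full for $c$* if $\deg_c(u)\ge\xi_{\pi u,c}$ in this graph. Put
$$F(u,v)=1\{u\text{ is full for }\sigma_{\pi v}\}+1\{v\text{ is full for }\sigma_{\pi u}\}.$$
This kernel is determined by $\mathcal H$, is equivariant and stepped, and lies in $2q\,\mathcal C$.

It is also $\gamma$-stable. On passing to a twin, the colour or fullness of $u$ can change only in three ways: $\pi(u)$ changes; $u$ lies on a changed edge; or an edge of $Y$ joins $u$ to a vertex where $\pi$ changes. The degrees in $Y$ have bounded second moments, because all densities are bounded. By Cauchy–Schwarz, the expected number of such vertices is $o(N)$.

Deleting $B$ lowers $\mathcal E$ by at least $\mathbb E\sum_{e\in B}F(e)$. Adding $B^\beta$ raises it by at most $\mathbb E\sum_{e\in B^\beta}F(e)$ plus the expected number of endpoints in $B^\beta$ that coincide with another endpoint in $B^\beta$. Since $p/z\le A_0^2$, that number is at most
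$$4b^2A_0^2/N+2bA_0^2/n\le4\eta b+o(N).$$
Apply Lemma 7 to $Fp$, and then use (5) and (10):
$$\mathbb E\sum_{e\in B^\beta}F(e)=b\,\mathbb E\int Fp\,d\gamma+o(N)\le\mathbb E\sum_{e\in B}F(e)+2q\eta b+4\theta b+o(N).$$
So $\mathcal E$ increases by at most $(2q+9)\eta b$ for large $N$.

**Conclusion.** Every step except the last deletes at least $\varepsilon_*N$ edges. So the number of steps is bounded, and we pass to a subsequence only finitely often. In total, $\mathcal A$ and $\mathcal B$ each increase by at most $6\eta m$.

Since $\mathcal B$ starts at $O(N)$ and stays nonnegative, the steps in Case 1 delete $O(N/\kappa)=O(\eta N)$ edges altogether. Hence $\mathcal E=O(\eta N)$ at the end. Finally, both $\sum_{v,c}\deg_c(v)$ and $\sum_{v,c}\xi_{\pi v,c}$ equal $2m$. So the left side of (9) equals $2\mathcal E$. ∎

## 7. Proof of Theorem 2

Write $F=F_\Phi$ and $f(\mathbf d)=\mathbb EF(\mathrm{CM}(\mathbf d))$. A function that is Lipschitz in total variation is bounded. So $F$ changes by $O(1)$ when an edge or an isolated vertex is added, and (T5) applies.

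In the setting of Section 6, write $\mathbf d^{\oplus M}$ for the degree sequence of $G$. We first prove that, along a subsequence,
$$f(\mathbf d^{\oplus M})\le Mf(\mathbf d)+o(N). \tag{11}$$

Given $G$, draw $\sigma$ with probability proportional to $\exp(N\Phi(\operatorname{st}(G,\sigma)))$. Then
$$f(\mathbf d^{\oplus M})=H(\sigma\mid\mathbf e)+N\,\mathbb E\Phi(\operatorname{st}(G,\sigma)). \tag{12}$$
Take $Y=(\pi,\mathbf y)$ from Proposition 10. Let $\Gamma_a$ be the graph formed by $\mathbf y$ on $V_a$, and let $\mathbf r$ be the degree sequence of $\mathbf y$. Since $\pi$ preserves $d$, (9) gives $\mathbb E\|\mathbf r-\mathbf d^{\oplus M}\|_1=o(N)$. By (T4), $H(\mathbf r)=o(N)$.

**The new graph is nearly uniform given its degrees.** Let $\mathbf r^a$ be the restriction of $\mathbf r$ to $V_a$, and let $2m_a$ be its sum. The number of lists of block edges with degrees $\mathbf r$ is
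$$\mathcal N(\mathbf r)=m!\prod_a\frac{(2m_a)!}{m_a!\prod_{v\in V_a}r_v!}.$$
For $\mathbf s\in\mathbb N^n$ with mean $\bar s$, put
$$\Psi(\mathbf s)=\tfrac12n\bar s\log(2\bar s/\mathrm e)-\sum_i\log s_i!.$$
Since $(2j)!/j!\le2(4j/\mathrm e)^j$ and $M=o(N)$,
$$\log\mathcal N(\mathbf r)\le m\log(Nn)+m\log\frac{\bar d}{2\mathrm e}+\sum_a\Psi(\mathbf r^a)+o(N).$$

We claim that $\Psi(\mathbf s)\le\Psi(\mathbf d)+C\|\mathbf s-\mathbf d\|_1$.

- If $\|\mathbf s-\mathbf d\|_1\le n\bar d/2$, use that $x\log x$ is Lipschitz on $[\bar d/2,3\bar d/2]$, and that $\log s_i!\ge\log d_i!-|s_i-d_i|\log\Delta$.
- Otherwise, $s!\ge(s/\mathrm e)^s$ and Jensen's inequality give $\Psi(\mathbf s)\le\frac12n\bar s\log(2\mathrm e/\bar s)\le n$, while $\Psi(\mathbf d)=O(n)$.

Substituting this bound and using (7), we obtain
$$\mathbb E\log\mathcal N(\mathbf r)\le m\log(Nn)-\operatorname{def}(\mathbf e)+o(N).$$
A block edge has $Nn$ possible values, and $H(\mathbf y\mid\mathbf r)=H(\mathbf y)-o(N)$. Therefore
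$$0\le\mathbb E\log\mathcal N(\mathbf r)-H(\mathbf y\mid\mathbf r)\le\operatorname{def}(\mathbf y)-\operatorname{def}(\mathbf e)+o(N)\le o(N). \tag{13}$$
The last inequality uses $\operatorname{def}(\mathbf y)\le\operatorname{def}(Y)$ and (8).

Thus, given $\mathbf r$, the law of $\mathbf y$ has expected relative entropy $o(N)$ from the uniform law on lists with these degrees. Under that uniform law, the $\Gamma_a$ are independent with laws $\mathrm{CM}(\mathbf r^a)$. Combine the inequality $\lambda\mathbb E_QZ\le\mathrm{KL}(Q\|P)+\log\mathbb E_P\mathrm e^{\lambda Z}$ with (T5), and let $\lambda\downarrow0$. This gives
$$\mathbb E\sum_aF(\Gamma_a)\le\mathbb E\sum_af(\mathbf r^a)+o(N)\le Mf(\mathbf d)+o(N). \tag{14}$$

**The colouring keeps its entropy.** By (13), $\operatorname{def}(Y)\ge\operatorname{def}(\mathbf e)-o(N)$. Together with (8), this gives
$$I(\xi;Y)=\operatorname{def}(Y\mid\xi)-\operatorname{def}(Y)\le I(\xi;\mathbf e)+o(N).$$
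By (9) and (T4), $H(\xi\mid\sigma,Y)=o(N)$. Also $H(\xi\mid\mathbf e)=H(\sigma\mid\mathbf e)$. Hence
$$H(\sigma\mid Y)\ge H(\sigma\mid\mathbf e)-o(N).$$

**The colouring keeps its star statistics.** The set $\pi(V_a)$ is independent of $\xi$. It consists of a uniformly chosen $1/M$ fraction of each degree class. So the empirical distribution of $\xi$ on $\pi(V_a)$ is within $O(n^{-1/2})$ of $\operatorname{st}(G,\sigma)$ in expectation. By (9),
$$\frac1M\sum_a\mathbb E\|\operatorname{st}(\Gamma_a,\sigma\circ\pi)-\operatorname{st}(G,\sigma)\|_1\to0 .$$

Now apply the Gibbs variational principle conditionally on $Y$, and use (12):
$$\mathbb E\sum_aF(\Gamma_a)\ge H(\sigma\circ\pi\mid Y)+n\sum_a\mathbb E\Phi(\operatorname{st}(\Gamma_a,\sigma\circ\pi))\ge f(\mathbf d^{\oplus M})-o(N).$$
With (14), this proves (11).

**Existence of the limit.** First suppose $D\le\Delta$. Take two sequences of degree sequences converging to $D$, along which $f$ divided by the length tends to $l_1$ and $l_2$ respectively. By (T5), we may assume that all degrees are at most $\Delta$ and all sums are even.

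For each member $\mathbf d$ of the first sequence, of length $n$, choose a member $\mathbf d'$ of the second of length $N'\ge n^2$. Put $M=\lfloor N'/n\rfloor$. After padding with fewer than $n$ zeros and reordering, $\mathbf d^{\oplus M}$ is within $o(N)$ of $\mathbf d'$ in $\ell^1$. So $f(\mathbf d^{\oplus M})/N\to l_2$, and (11) gives $l_2\le l_1$. By symmetry, $l_1=l_2$. Hence $f(\mathbf d_n)/n$ converges to a limit that depends only on $\Phi$ and the law of $D$.

For general $D$, replace every degree by its minimum with $\Delta$. By (T5), this changes $f(\mathbf d_n)/n$ by at most $C\,\mathbb E(D-\Delta)_++o(1)$. Letting $\Delta\to\infty$ proves convergence of the means. The concentration bound in (T5) and the Borel–Cantelli lemma give almost sure convergence.

Finally, for every $\lambda>0$,
$$0\le\frac{F_{\lambda\Phi}(G_n)}{\lambda n}-\max_\sigma\Phi(\operatorname{st}(G_n,\sigma))\le\frac{\log q}\lambda .$$
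So the maximum converges as well. ∎

## 8. Proofs of Theorem 1 and Corollary 3

### Proof of Theorem 1

**Convergence.** First suppose all degrees are at most $\Delta$. Take $q=k$. For a distribution $\nu$ of stars $(a,(x_c)_c)$, put
$$\Phi(\nu)=-\frac12\int\min\Bigl(\Delta,\sum_{c\ne a}x_c\Bigr)d\nu-\Delta\sum_{c=1}^k\Bigl|\nu(a=c)-\frac1k\Bigr| .$$
This function is Lipschitz. A colouring with star distribution $\nu$ can be balanced by recolouring at most $n\sum_c|\nu(a=c)-1/k|+k$ vertices. Each recolouring changes the cut by at most $\Delta$. Hence
$$w_k(G_n)=-n\max_\sigma\Phi(\operatorname{st}(G_n,\sigma))+O(k\Delta),$$
and Theorem 2 gives convergence.

The parameter $w_k$ satisfies (T5) with $c=1$. Truncation and concentration therefore extend the result to all $D$, as in Section 7. Applying (T5) to sorted degree sequences gives $|\omega_k(D)-\omega_k(D')|\le2W_1(D,D')$.

**Positivity.** If $\mathbb P(D\ge3)=0$, we may compute $\omega_k(D)$ with degrees at most $2$. Such graphs are unions of paths and cycles, so $w_k\le2k$ and $\omega_k(D)=0$.

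Now assume $\mathbb P(D\ge3)>0$. We use the following theorem of Bollobás and Riordan [5, Theorem 2]. For every $\varepsilon>0$ there is $\delta>0$ such that, whenever $n$ is large and the empirical distribution of $\mathbf d$ is sufficiently close to $D$ in $W_1$, the two largest component sizes of $\mathrm{CM}(\mathbf d)$ satisfy
$$\mathbb P(|L_1-\rho(D)n|\ge\varepsilon n)\le\mathrm e^{-\delta n},\qquad\mathbb P(L_2\ge\varepsilon n)\le\mathrm e^{-\delta n}. \tag{15}$$

Suppose $\rho(D)\le1/k$. List the vertices component by component, starting with the largest, and cut the list into $k$ balanced intervals. By (15), with high probability every cut edge meets a set of $o(n)$ vertices. The degrees are uniformly integrable, so there are $o(n)$ cut edges. Thus $\omega_k(D)=0$.

Suppose $\rho(D)>1/k$. Take $\delta$ from (15) with $\varepsilon=(\rho(D)-1/k)/2$. Let $\alpha>0$ be small and put $j=\lfloor\alpha n\rfloor$. If $w_k\le\alpha n$, then deleting some $j$ edges leaves no component larger than $\lceil n/k\rceil$.

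Number the $m=O(n)$ edges at random, and delete those with indices in a fixed $j$-set. Given its degrees, the remaining graph is a configuration model. Its degree distribution is within $2\alpha+o(1)$ of $D$ in $W_1$. A union bound and (15) give
$$\mathbb P(w_k\le\alpha n)\le\binom mj\mathrm e^{-\delta n},$$
which tends to zero for small $\alpha$. Thus $\omega_k(D)\ge\alpha>0$. ∎

### Proof of Corollary 3

(a) For bounded degrees, the log-partition function equals $F_\Phi$ for a bounded linear $\Phi$. The general case follows by truncation and (T5).

(b) Apply Theorem 2 to $\Phi=-\|\cdot-\nu\|_1$, for $\nu$ in a countable dense subset of the compact space of star distributions. Almost surely, the distance functions of the sets $\{\operatorname{st}(G_n,\sigma):\sigma\}$ converge at all these points. They are $1$-Lipschitz, so they converge uniformly. Hence these sets converge in Hausdorff distance, for every $q$.

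We pass from stars to balls by a standard recoding; compare [24]. Given a colouring $\sigma_0$ of a graph $G$, let $\sigma_{j+1}(v)$ be the star of $v$ under $\sigma_j$. Then $\sigma_r$ has boundedly many possible values. The value $\sigma_r(v)$ determines $\sigma_j(v)$ for all $j\le r$. It also determines the coloured universal cover at $v$ to depth $r$, and hence the coloured $r$-ball whenever that ball is a tree.

Suppose a colouring $\tau_r$ of another graph $G'$ has star distribution within $\varepsilon$ of $\operatorname{st}(G,\sigma_r)$. Obtain $\tau_j$ from $\tau_r$ by the same maps that recover $\sigma_j$ from $\sigma_r$. At all but an $\varepsilon$ fraction of the vertices of $G'$, the $\tau_r$-star also occurs in $(G,\sigma_r)$. At such a vertex $v$, the value $\tau_{j+1}(v)$ is the $\tau_j$-star of $v$ for every $j<r$.

So $\tau_r$ agrees with the $r$-th recoding of $\tau_0$, except on an $O(\varepsilon)$ fraction of the vertices. The coloured $r$-ball distributions of $(G,\sigma_0)$ and $(G',\tau_0)$ therefore differ in total variation by at most $O(\varepsilon)$ plus the fractions of $r$-balls that are not trees.

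For $G_n$, that fraction has mean $O(1/n)$, and it tends to zero almost surely by the switching martingale. Hence the sets of coloured $r$-ball distributions form a Cauchy sequence in Hausdorff distance. ∎
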